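\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Unique continuation and free boundary estimates for thin obstacle problems with an arbitrary monotone boundary law}
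\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study harmonic functions whose normal derivative is related to their trace by an arbitrary maximal monotone graph. This class contains the Signorini problem and all of its penalizations. We prove that the free boundary is rectifiable and has finite Minkowski content, with a bound independent of the graph. We also prove strong unique continuation under the sole condition that the trace and the inner normal derivative have the same sign. For Lipschitz coefficients we obtain the free boundary estimates near points of finite order, and we show that penalized free boundaries converge in $C^1$ to the regular free boundary of the Signorini problem. The proofs rest on a three-spheres theorem at integer exponents, which takes the place of Almgren's monotonicity formula.
\end{abstract}

\section{Introduction}

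This paper concerns the free boundary in the problem
\begin{equation}\label{main}
\Delta u=0\ \text{ in }B_1^+,\qquad \partial_nu\in\beta(u)\ \text{ on }B_1',
\end{equation}
and in its counterpart with variable coefficients. Here $n\ge2$ and $\beta$ is a maximal monotone graph in $\R\times\R$. We write $x=(x',x_n)$, identify $\{x_n=0\}$ with $\R^{n-1}$, and denote the tangential gradient by $\nabla'$. For $x\in\R^{n-1}$ we put $B_r^+(x)=B_r(x)\cap\{x_n>0\}$, $B_r'(x)=B_r(x)\cap\R^{n-1}$, and
\[
\|w\|_{x,r}=\Big(r^{-n}\int_{B_r^+(x)}w^2\Big)^{1/2},\qquad \|w\|_r=\|w\|_{0,r}.
\]

Problem \eqref{main} is the model of Duvaut and Lions \cite{DL} for semi-permeable walls and for the control of temperature at the boundary. The graph $\beta$ is the response of the wall, or of the thermostat, and monotonicity is the natural restriction on it. Existence and $H^2$ regularity for a general graph are due to Brezis \cite{B1}. The free boundary is the place where the response changes regime, that is, the boundary of a level set of $u$ in $B_1'$.

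So far the free boundary has been studied for particular graphs. For the \emph{Signorini problem} $u\ge0$, $\partial_nu\le0$, $u\,\partial_nu=0$, the regular and singular sets were described in \cite{ACS} and \cite{GP}. Focardi and Spadaro \cite{FoS} proved that the whole free boundary is rectifiable and has finite Minkowski content, and Lipschitz coefficients are treated in \cite{AFS}. A graph with a single jump is considered in \cite{ALP}. The \emph{two-penalty law}
\begin{equation}\label{penalty}
\beta(z)=k_+(z^+)^{p-1}-k_-(z^-)^{p-1}
\end{equation}
was studied by Danielli and Jain \cite{DJ}. Danielli and Krummel \cite{DK}, whose paper is our starting point, allow variable coefficients and obstacles. They show that for $p\ge2$ the free boundary points of finite frequency lie in countably many $C^1$ manifolds.

These works rely on formulas of Almgren type, which exploit the homogeneity of $\beta$ or treat it as a term of lower order. No such formula is known for a general graph. Moreover, the constants in \cite{DK} depend on the size of $k_\pm$, and so give no information in the limit $k_-\to\infty$ which leads to the Signorini problem. Estimates for the solution which are uniform in the penalty can be found in \cite{J}. Our main result controls the free boundary for every graph, uniformly in the graph.

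\begin{theorem}\label{thm:laws}
Let $\beta$ be any maximal monotone graph and let $u\in H^2(B_1^+)$ solve \eqref{main}. Assume that $0<\|\nabla'u\|_1\le M\|\nabla'u\|_{1/2}$. For every $t\in\R$ the set
\[
\Sigma_t=\big(\partial\{u>t\}\cup\partial\{u<t\}\big)\cap B'_{1/2},
\]
with boundaries taken in $B_1'$, is $(n-2)$-rectifiable. For each $\epsilon\in(0,1)$ it can be covered by $C\epsilon^{2-n}$ balls of radius $\epsilon$. In particular $\mathcal H^{n-2}(\Sigma_t)\le C$. The constant $C$ depends only on $n$ and $M$, and not on $\beta$ or $t$.
\end{theorem}

The substitute for Almgren's formula uses nothing but the inequality $w\,\partial_nw\ge0$ on $B_1'$, which we understand as
\begin{equation}\label{sign}
\int_{B_1^+}\nabla w\cdot\nabla(\phi w)\le0\qquad\text{for all }0\le\phi\in C_c^\infty(B_1).
\end{equation}

\begin{theorem}\label{thm:uc}
Let $w\in H^1(B_1^+)$ be harmonic and satisfy \eqref{sign}, with $0<\|w\|_1\le M\|w\|_{1/2}$. There is $C=C(n,M)$ such that, for $x\in\overline{B'_{1/2}}$ and $0<r\le1/8$,
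\[
\|w\|_{x,2r}\le C\|w\|_{x,r},\qquad \|w\|_{x,r}\ge r^C\|w\|_1 .
\]
\end{theorem}

This applies to the Robin condition $\partial_nw=Vw$ with $V\ge0$, however large or irregular $V$ may be. Without a sign, strong unique continuation is known for $V\in L^s$ with $s>n-1$ \cite{Li}; for a sublinear condition in the plane see \cite{LTY}. Theorem \ref{thm:uc} also applies to the difference of any two solutions of \eqref{main}. For instance, two solutions of the Signorini problem which agree to infinite order at a free boundary point are equal.

We now turn to variable coefficients. Let $A$ be a symmetric matrix with $\lambda I\le A\le\lambda^{-1}I$ and Lipschitz constant at most $L$.

\begin{definition}\label{def:mono}
We call $u\in H^1(B_1^+)$ a \emph{monotone solution} if there is $g\in L^1_{\rm loc}(B_1')$ such that
\begin{equation}\label{weak}
\int_{B_1^+}A\nabla u\cdot\nabla\zeta+\int_{B_1'}g\,\zeta=0\qquad\text{for all }\zeta\in C_c^\infty(B_1),
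\end{equation}
and if, for all $x,y\in B_1'$ outside a null set, $u(x)g(x)\ge0$ and
\begin{equation}\label{mono}
u(x)>u(y)\ \Longrightarrow\ g(x)-g(y)\ge-L|x-y|\big(|g(x)|+|g(y)|+|u(x)|+|u(y)|\big).
\end{equation}
We denote by $Z(u)$ the closed set of points $x\in B_1'$ such that $u$ takes both signs in every $B_r^+(x)$.
\end{definition}

The definition covers $g\in\beta(u)$ for any monotone graph through the origin. It covers \eqref{penalty} for all $p>1$ when $k_\pm=K_\pm\kappa_\pm(x)$, with constants $K_\pm\ge0$ and Lipschitz functions $\kappa_\pm\ge1$; here $L$ does not depend on $K_\pm$ or $p$. It also covers bounded solutions of \eqref{penalty} for $p\ge2$ and arbitrary Lipschitz $k_\pm\ge0$, which is the setting of \cite{DK} with zero obstacle. For nontrivial solutions of these penalized problems, Hopf's lemma gives $Z(u)=\{u=0\}\cap B_1'$. For the Signorini problem it shows that $Z(u)$ contains the free boundary.

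\begin{theorem}\label{thm:var}
There are $L_0>0$ and $C$, depending only on $n$, $\lambda$ and $M$, with the following property. If $u$ is a monotone solution with $L\le L_0$ and $0<\|u\|_1\le M\|u\|_{1/2}$, then $Z(u)\cap B'_{1/2}$ is $(n-2)$-rectifiable, and for each $\epsilon\in(0,1)$ it can be covered by $C\epsilon^{2-n}$ balls of radius $\epsilon$.

For arbitrary $L$, the set $Z(u)$ is rectifiable and has finite upper $(n-2)$-dimensional Minkowski content near every point at which $u$ does not vanish to infinite order.
\end{theorem}

Vanishing to infinite order is excluded by Theorem \ref{thm:uc} when $A=I$, and by \cite{Li} for \eqref{penalty} with $p\ge2$. We do not know whether it can occur when both $A$ and the law are general. Our last result says that the regular part of the free boundary is stable under any change of the law.

\begin{theorem}\label{thm:reg}
Let $u_k$ and $u$ be monotone solutions with the same $A$ and $L$, and let $u_k\to u$ in $L^2(B_1^+)$. Suppose that $x_0\in Z(u)$ and $\limsup_{r\to0}r^{-2}\|u\|_{x_0,r}=\infty$. Then, in a fixed neighborhood of $x_0$ and for $k$ large, $Z(u)$ and $Z(u_k)$ are graphs over one hyperplane of $\R^{n-1}$. They are bounded in $C^{1,\alpha}$ independently of $k$, for some $\alpha=\alpha(n)>0$, and $Z(u_k)\to Z(u)$ in $C^1$.
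\end{theorem}

At a regular point of the Signorini problem the solution grows like $r^{3/2}$. Hence near such a point the penalized free boundaries are uniformly $C^{1,\alpha}$, and they converge to the Signorini free boundary as the penalty tends to infinity.

The proofs start from the observation that the Mellin symbol of the Dirichlet-to-Neumann map has nonnegative real part on every line $\Re\mu=d$ with $d$ an integer. This leads to the three-spheres theorem, Theorem \ref{thm:three}, according to which $r^{-d}\|w\|_r$ is almost decreasing up to some radius and almost increasing beyond it. Since the difference of two translates of a solution satisfies \eqref{sign}, we can use this theorem to compare $u$ at two different points. The outcome is a flatness estimate for the free boundary, from which we obtain the measure bound by counting intersections with lines.

Several ingredients have precedents. Weighted positivity of the fractional Laplacian was studied in \cite{E}, and unique continuation under sign conditions on the trace alone in \cite{BR}. Pairings with harmonic functions whose Cauchy data have a sign are used for the Signorini problem in \cite[Appendix B]{FRS} and \cite{FrS}. The passage from positivity of a symbol to a monotone indefinite quadratic form is familiar from the Kalman--Yakubovich--Popov lemma. Covering by balls in which an index drops follows \cite{NV} and \cite{FoS}, although we need no Reifenberg theorem. Lemma \ref{lem:pos} is an argument of De Silva and Savin \cite{DS}.

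\subsection{Structure of the paper}
Section 2 introduces the classes of functions that we use. Sections 3 and 4 contain the weighted inequality and the three-spheres theorem. In Section 5 we deduce growth estimates and prove Theorem \ref{thm:uc}. In Section 6 we compare a solution at two points, and in Section 7 we study two-dimensional blow-ups. Theorems \ref{thm:var} and \ref{thm:laws} are proved in Section 8, and Theorem \ref{thm:reg} in Section 9.

\section{Preliminaries}

Unless otherwise stated, $C$ and $c$ are positive constants depending only on $n$, $\lambda$, and the integer $d$ in use. A \emph{test function in $B_s$} is an element of $H^1(B_s^+)$ which vanishes near $\partial B_s$. Local statements are always meant up to the flat boundary.

\begin{definition}\label{def:diss}
A function $w\in H^1(B_R^+)$ is \emph{dissipative}, with matrix $A$ and error $\omega:(0,R]\to[0,\infty)$, if there is a linear functional $\cF$ on test functions such that
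\begin{enumerate}
\item[(a)] $\int A\nabla w\cdot\nabla\zeta=\cF(\zeta)$ whenever $\zeta=0$ on $B_R'$;
\item[(b)] $\int A\nabla w\cdot\nabla(\phi w)\le\cF(\phi w)$ for all Lipschitz $\phi\ge0$ with compact support in $B_R$;
\item[(c)] $|\cF(\zeta)|\le\omega(s)s^{(n-2)/2}\|\nabla\zeta\|_{L^2}$ for all test functions $\zeta$ in $B_s$.
\end{enumerate}
We denote by $\cS$ the class obtained for $A=I$ and $\omega=0$, in a half-ball or locally in $\overline{\R^n_+}$.
\end{definition}

Thus $\cS$ is the class in Theorem \ref{thm:uc}. Condition (b) gives the Caccioppoli inequality
\begin{equation}\label{cacc}
s\|\nabla w\|_{s/2}\le C\big(\|w\|_s+\omega(s)\big),
\end{equation}
and its analogue for other ratios of the radii. Consequently, an $L^2$-bounded sequence of dissipative functions with $A_j\to I$ uniformly and $\omega_j\to0$ has a subsequence which converges in $L^2_{\rm loc}$. By lower semicontinuity, the limit is in $\cS$.

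If $w\in\cS$, then the even extensions of $w^+$ and $w^-$ are subharmonic. Indeed, (b) says that $\Delta(w^2)\ge2|\nabla w|^2$. So $w$ is locally bounded, and (b) extends to bounded $\phi\in H^1$. It remains to take $\phi=\zeta w^\pm/(w^\pm+\eps)^2$ with $\zeta\ge0$ and let $\eps\to0$.

\begin{lemma}\label{lem:flux}
Let $u$ be a monotone solution. Then $\int A\nabla u^\pm\cdot\nabla\zeta\le0$ for all test functions $\zeta\ge0$. For all test functions $\zeta$ in $B_s$,
\begin{equation}\label{flux}
\int_{B_s'}|g|\,|\zeta|\le C\|\nabla u\|_{L^2(B_s^+)}\|\nabla\zeta\|_{L^2}.
\end{equation}
Moreover, $u$ is dissipative with error zero.
\end{lemma}

\begin{proof}
For the first claim, insert $\zeta\min\{u^\pm/\eps,1\}$ in \eqref{weak}, with $\zeta\ge0$ smooth, and use $ug\ge0$. Hence $\int A\nabla u^\pm\cdot\nabla\zeta=-\int\zeta\,d\mu_\pm$ for some measures $\mu_\pm\ge0$. Since $g\,dx'=\mu_+-\mu_-$, we have $|g|\,dx'\le\mu_++\mu_-$, which gives \eqref{flux}. Thus \eqref{weak} holds for all test functions, and the last claim follows.
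\end{proof}

For $x\in\R^{n-1}$ write $A(x)=T_xT_x^{t}$, where $T_x$ is upper triangular with positive diagonal. The matrix $T_x$ preserves $\R^n_+$ and is a smooth function of $A(x)$. The function
\[
u_x(z)=u(x+T_xz)
\]
is a monotone solution with matrix $A_x(z)=T_x^{-1}A(x+T_xz)T_x^{-t}$ and flux $g_x(z)=g(x+T_xz)/(T_x)_{nn}$. Note that $A_x(0)=I$. For $w\in\cS$ we put $w_x=w(x+\cdot)$.

Dilating $B_r$ to $B_1$, with $r\le1$, replaces $L$ by $rL$. We may therefore work under the following assumption.

\begin{hypothesis}\label{hyp}
The function $u$ is a monotone solution in $B_{10}^+$ with $|A-I|\le\delta$ and $L\le\delta$, where $\delta$ is small in terms of $n$ and $d$. The centers $x,y$ lie in $B_2'$.
\end{hypothesis}

Under Hypothesis \ref{hyp} we have $|A_x(z)-I|\le C\delta|z|$ and
\begin{equation}\label{change}
u_y(z)=u_x(h+Sz),\qquad h=T_x^{-1}(y-x),\qquad |S-I|\le C\delta|x-y|.
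\end{equation}

\begin{lemma}\label{lem:diff}
Assume Hypothesis \ref{hyp} and let $h\in B_1'$. Then $v=u_y-u_x(\cdot+h)$ is dissipative in $B_1^+$, with matrix $A_y$ and error
\[
\omega(s)=C\delta\big(|x-y|+|h|\big)\big(\|u_y\|_{2s}+\|u_x\|_{h,2s}\big).
\]
\end{lemma}

\begin{proof}
Denote by $\bar u,\bar A,\bar g$ the translates by $h$ of $u_x,A_x,g_x$, and let $\varrho=\delta(|x-y|+|h|)$. Then $|A_y-\bar A|\le C\varrho$. Let $f=g_y-\bar g$ on the set where $v(g_y-\bar g)<0$, and $f=0$ elsewhere. By \eqref{mono},
\[
|f|\le C\varrho\big(|g_y|+|\bar g|+|u_y|+|\bar u|\big).
\]
Put $\cF(\zeta)=\int(\bar A-A_y)\nabla\bar u\cdot\nabla\zeta-\int_{B_1'}f\zeta$. Subtracting the two equations gives
\[
\int A_y\nabla v\cdot\nabla\zeta=\cF(\zeta)-\int_{B_1'}(g_y-\bar g-f)\zeta,\qquad v\,(g_y-\bar g-f)\ge0 .
\]
This proves (a) and (b). Condition (c) follows from \eqref{flux}, \eqref{cacc} and the trace inequality.
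\end{proof}

We call a monotone solution \emph{exact} if $A=I$ and $L=0$.

\begin{lemma}\label{lem:limit}
Any $L^2_{\rm loc}$ limit of monotone solutions with $A_j\to I$ and $L_j\to0$ is an exact solution. If $w$ is exact, then $\partial_ew\in\cS$ for $e\in\R^{n-1}$, $w\in H^2_{\rm loc}$, and the trace of $w$ is locally Lipschitz. Moreover $\partial_nw\in\partial j(w)$ a.e., for some lower semicontinuous convex $j:\R\to[0,\infty]$ with $j(0)=0$.
\end{lemma}

\begin{proof}
In both cases $w$ and $w(\cdot+h)-w$ belong to $\cS$, by the argument of Lemma \ref{lem:diff}. The difference quotients are locally bounded in $L^2$, so $\partial_ew\in\cS$. Hence $\nabla'w$ is locally bounded and locally in $H^1$, and $w\in H^2_{\rm loc}$ because $w$ is harmonic. With $g=\partial_nw$, condition (b) now gives $w(x)g(x)\ge0$ and $(w(x)-w(y))(g(x)-g(y))\ge0$ for a.e.\ $x,y$, and hence at all Lebesgue points of $g$. So the pairs $(w(x),g(x))$, together with $(0,0)$, lie in a maximal monotone graph. Every such graph is a subdifferential.
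\end{proof}

\begin{lemma}\label{lem:pos}
Let $w_j$ be elements of $\cS$, or monotone solutions with the same $\lambda$. Suppose that $w_j\to w$ in $L^2(B_1^+)$ and $w>0$ in $B_1^+$. Then $w_j>0$ in $B_{1/2}^+$ for large $j$.
\end{lemma}

\begin{proof}
Let $x\in B'_{1/2}$, and let $\kappa,\tau>0$ be small. Suppose that for some $b>0$
\begin{equation}\label{iter}
w_j\ge b\ \text{ in }B_r^+(x)\cap\{x_n\ge\tau r\},\qquad w_j\ge-\kappa b\ \text{ in }B_r^+(x).
\end{equation}
If $\kappa=\kappa(n,\lambda)$ is small, Harnack's inequality for $w_j+\kappa b$ gives $w_j\ge\kappa b$ in $B^+_{r/2}(x)\cap\{x_n\ge\tau r/2\}$. The subsolution $w_j^-$ vanishes outside a strip of width $\tau r$. So $w_j^-\le C\tau^{1/2}\kappa b\le\kappa^2b$ in $B^+_{r/2}(x)$, if $\tau$ is small. Thus \eqref{iter} holds with $r/2$ and $\kappa b$ in place of $r$ and $b$. By iteration, $w_j(x+te_n)>0$ for $0<t<r$.

Now $w_j\to w$ locally uniformly in the interior, and $w_j^-\to0$ uniformly in $B^+_{3/4}$. Hence \eqref{iter} holds for $r=1/4$, all $x\in B'_{1/2}$, and large $j$.
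\end{proof}

\section{A weighted inequality}

Fix an integer $d\ge1$, and let $\Sp$ be the upper unit half-sphere. Let $\cN_d$ and $\cD_d$ be the spaces of homogeneous harmonic polynomials of degree $d$ which are even and odd in $x_n$, respectively. They have opposite parities in $x'$, so they are orthogonal in $L^2(\Sp)$. Let $\Pi_N$ and $\Pi_D$ be the orthogonal projections onto them, and set
\[
\Pi=\Pi_N+\Pi_D,\qquad J=\Pi_N-\Pi_D .
\]
We use coordinates $x=e^t\theta$ and put $\tilde w(t,\theta)=e^{-dt}w(e^t\theta)$. If $\zeta=|x|^{2-n-d}\xi(t,\theta)$, then
\[
\int\nabla w\cdot\nabla\zeta=E(\tilde w,\xi):=\iint_{\R\times\Sp}(\partial_t+d)\tilde w\,(\partial_t-d-n+2)\xi+\nabla_\theta\tilde w\cdot\nabla_\theta\xi .
\]
The distance of $\phi(t,\theta)$ from the stationary solutions is measured by
\[
e_\phi(t)=\|\partial_t\phi(t)\|^2_{L^2(\Sp)}+\|\phi(t)-\Pi\phi(t)\|^2_{H^1(\Sp)} .
\]

\begin{proposition}\label{prop:weighted}
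There is $1\le K_d\le(2d)^{C(n)}$ with the following property. Let $\phi\in H^1(\R\times\Sp)$, and let $\ell$ be a bounded linear functional on this space. Suppose that $E(\phi,\xi)=\ell(\xi)$ whenever $\xi=0$ on $\R\times\partial\Sp$, and that $E(\phi,\phi)\le\ell(\phi)$. Then
\[
\int_\R e_\phi\,dt\le K_d\,\ell(J\phi)+K_d^2\|\ell\|^2 .
\]
\end{proposition}

The reason for this is the following property of Euler's function. Put $\gamma(z)=\Gamma(z+\frac12)/\Gamma(z)$. For an integer $k\ge0$ and $\mu=d+i\tau$ with $\tau\in\R$, let
\[
a=\frac{k-\mu}2,\qquad b=\frac{k+\mu+n-2}2,\qquad \sigma=2\gamma(a)\gamma(b).
\]

\begin{lemma}\label{lem:symbol}
Let $\varsigma=\sigma$ if $d-k$ is even, and $\varsigma=1/\sigma$ if $d-k$ is odd. Let $\kappa=\min\{1,|\tau|\}$ if $k\le d$, and $\kappa=1$ if $k>d$. If $k+|\tau|\le C_0d$, then $\Re\varsigma\ge(2d)^{-C}\kappa^2$, with $C=C(n,C_0)$. If $k\le d$ and $\tau=0$, then $\varsigma=0$.
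\end{lemma}

\begin{proof}
Let $\Re z\ge\frac12$ and $\Im z\ge0$. Stirling's formula shows that $|\gamma(z)|$ is comparable to $|z|^{1/2}$. Gauss' product formula gives $\arg\gamma(z)=\sum_{j\ge0}(-1)^j\vartheta_j$, where $\vartheta_j=\arg(z+j/2)$. The sequence $(\vartheta_j)_{j\ge-1}$ is convex and decreases to zero. So the sum lies between $\vartheta_0/2$ and $\vartheta_{-1}/2$, and therefore
\begin{equation}\label{arg}
\tfrac12\arg z\le\arg\gamma(z)\le\tfrac\pi4 .
\end{equation}
By conjugation we may assume $\tau\ge0$. If $k>d$, then \eqref{arg} applies to $\bar a$ and to $b$, so $|\arg\sigma|\le\pi/4$ and the claim follows. If $k\le d$, the reflection formula gives
\[
\sigma=2\tan(\pi a)\,\gamma(\tfrac12-a)\,\gamma(b).
\]
Here $\tan(\pi a)=-i\tanh(\pi\tau/2)$ if $d-k$ is even, and $\tan(\pi a)=-i\coth(\pi\tau/2)$ if it is odd. Thus $|\varsigma|\ge(2d)^{-C}\kappa$, and $\varsigma=0$ at $\tau=0$. Applying \eqref{arg} to $\frac12-a$ and to $b$, we find $-\frac\pi2+\frac12\arg b\le\arg\sigma\le0$ for $\tau>0$. Hence $\Re\varsigma\ge|\varsigma|\sin(\frac12\arg b)\ge(2d)^{-C}\kappa^2$.
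\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weighted}]
In this proof $P$ denotes constants bounded by $(2d)^{C(n)}$. We take the Fourier transform in $t$ and expand in an orthonormal basis of real spherical harmonics on $\partial\Sp$. If $n=2$, these are the even function, of degree $0$, and the odd function, of degree $1$. Both decompositions are orthogonal for the norms involved, and they commute with $\Pi$ and $J$.

Fix a frequency $\tau$ and a harmonic of degree $k$. The unknown is now a complex function $\phi$ of the latitude $\vartheta\in(0,\pi/2)$, the functional $\ell$ is antilinear, and
\[
E(\phi,\xi)=\int_\Sp\nabla_\theta\phi\cdot\nabla_\theta\bar\xi-\mu(\mu+n-2)\phi\bar\xi .
\]
The norm is given by $\|\phi\|^2=\|\phi\|_{H^1}^2+\tau^2\|\phi\|_{L^2}^2$. We know that $E(\phi,\xi)=\ell(\xi)$ whenever $\xi(0)=0$. It suffices to prove
\begin{equation}\label{modal}
\tau^2\|\phi\|_{L^2}^2+\|\phi-\Pi\phi\|_{H^1}^2\le K_d\Re\big[E(\phi,\phi)-\ell(\phi)+\ell(J\phi)\big]+K_d^2\|\ell\|^2 .
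\end{equation}
If $k+|\tau|\ge C_0d$ with $C_0=C_0(n)$ large, then $\Re E(\phi,\phi)\ge\frac12\|\phi\|^2$, and \eqref{modal} follows. So assume that $k+|\tau|\le C_0d$.

The Neumann eigenvalues in this sector are $j(j+n-2)$ with $j=k,k+2,\dots$, and the Dirichlet eigenvalues correspond to $j=k+1,k+3,\dots$. We have
\[
|j(j+n-2)-\mu(\mu+n-2)|\ge|j-d|(j+d).
\]
Hence the Dirichlet problem for $E$ is uniquely solvable, with bound $P$, if $d-k$ is even. The same is true of the Neumann problem if $d-k$ is odd.

The finite energy solutions of the homogeneous equation are the multiples of $\cos^k\vartheta\;{}_2F_1(a,b;a+b+\frac12;\cos^2\vartheta)$. By the connection formula for ${}_2F_1$ at the point $1$, such a solution $Y$ satisfies $-Y'(0)=\sigma Y(0)$. Also $E(Y,\xi)=-Y'(0)\overline{\xi(0)}$ for all $\xi$.

If $d-k$ is even, normalize $Y(0)=1$. Write $\phi=\phi_0+mY$ with $m\in\mathbb C$, where $\phi_0$ solves the Dirichlet problem with datum $\ell$. Since $\phi-m\bar Y$ vanishes at $0$ and $E(\phi_0,\bar Y)=E(Y,\bar\phi_0)=0$,
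\[
E(\phi,\phi)-\ell(\phi)=E(\phi,m\bar Y)-\ell(m\bar Y)=\sigma|m|^2-\ell(m\bar Y).
\]
If $d-k$ is odd, normalize $Y'(0)=-1$, so that $Y(0)=1/\sigma$. Write $\phi=\phi_0+mY$, where $E(\phi_0,\xi)=\ell(\xi)$ for all $\xi$. Then $\phi_0(0)=E(Y,\bar\phi_0)=\ell(\bar Y)$, and so
\[
\Re\big[E(\phi,\phi)-\ell(\phi)\big]=\Re\big(m\,\overline{\phi(0)}\big)=|m|^2\Re\frac1\sigma+\Re\ell(m\bar Y).
\]
We have $J=\Pi$ in the first case and $J=-\Pi$ in the second. In both cases, therefore,
\begin{equation}\label{modal2}
\Re\big[E(\phi,\phi)-\ell(\phi)+\ell(J\phi)\big]=|m|^2\Re\varsigma\pm\Re\ell(\Pi\phi-m\bar Y).
\end{equation}

We have $\|\phi_0\|\le P\|\ell\|$ and $\|Y\|\le P$. If $k\le d$, then at $\tau=0$ the function $Y$ is real, and it belongs to $\cN_d$ or $\cD_d$ because $\varsigma=0$. By the resolvent identity, $Y$ differs from its value at $\tau=0$ by at most $P|\tau|$. Hence, for all $k$,
\[
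\|\Pi\phi-m\bar Y\|+\|\phi-\Pi\phi\|+|\tau|\,\|\phi\|\le P\big(\kappa|m|+\|\ell\|\big).
\]
Together with \eqref{modal2}, Lemma \ref{lem:symbol} and Young's inequality, this proves \eqref{modal}.
\end{proof}

We apply the proposition to $\phi=\eta\tilde w$, where $w$ is dissipative in $B_1^+$ and $\eta=\eta(t)$ is Lipschitz with compact support in $(-\infty,0)$. By (a) and (b), its hypotheses hold with $\ell=\ell_0+\ell_1$, where
\begin{align*}
\ell_0(\xi)&=E(\eta\tilde w,\xi)-E(\tilde w,\eta\xi)=\iint\eta'\big(\tilde w\,\partial_t\xi-\xi\,\partial_t\tilde w-(2d+n-2)\tilde w\xi\big),\\
\ell_1(\xi)&=\cF(\zeta)+\int(I-A)\nabla w\cdot\nabla\zeta,\qquad\zeta=|x|^{2-n-d}\eta\xi .
\end{align*}
Since $J$ is self-adjoint,
\begin{equation}\label{Q}
\ell_0(J\phi)=\int\big((\eta')^2-(2d+n-2)\eta\eta'\big)Q\,dt,\qquad Q=\|\Pi_N\tilde w\|_{L^2(\Sp)}^2-\|\Pi_D\tilde w\|_{L^2(\Sp)}^2 .
\end{equation}

\begin{corollary}\label{cor:sucp}
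If $w\in\cS$ in $B_1^+$ and $w\not\equiv0$, then $\|w\|_r\ge c\,r^d$ for all $r\le1/8$, for some $c>0$ and $d$ depending on $w$.
\end{corollary}

\begin{proof}
Let $\eta$ be piecewise linear, equal to $1$ for $r/2\le e^t\le1/4$, and supported in $r/4\le e^t\le1/2$. Here $\ell_1=0$. Proposition \ref{prop:weighted}, \eqref{Q} and \eqref{cacc} give
\[
\|\partial_t\phi\|_{L^2}\le(2d)^{C(n)}4^d\big(r^{-d}\|w\|_r+\|w\|_1\big).
\]
Since $\phi=0$ for $e^t\ge1/2$, the left-hand side is at least $c(n)\,8^d\|w\|_{L^2(B^+_{1/8}\setminus B_{1/16})}$. This norm is positive, because $w$ is harmonic. For $d$ large the term $\|w\|_1$ can be absorbed.
\end{proof}

\section{The three-spheres theorem}

For $d\ge1$ we define
\[
\sa_d(w,s)=\frac{\|w\|_s}{s^d},\qquad
\sN_d(w,s)=\min_{p\in\cN_d}\frac{\|w-p\|_s}{s^d},\qquad
\sD_d(w,s)=\min_{q\in\cD_d}\frac{\|w-q\|_s}{s^d}.
\]
We omit $d$ or $w$ when they are clear from the context. Note that $\sN\le\sa$ and $\sD\le\sa$.

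\begin{theorem}\label{thm:three}
There are $C_d\ge1$ and $\delta_d>0$, depending only on $n$ and $d$, with the following property. Let $0<r\le R$, and let $w$ be dissipative in $B_R^+$. Suppose that $|A(x)-I|\le\delta_d|x|/R$, and that $\omega(s)\le\cE s^d$ for $r\le s\le R$. Then
\[
\sup_{[r,R]}\sa+\Big(\int_r^R\min\{\sN,\sD\}^2\,\frac{ds}s\Big)^{1/2}\le C_d\Big(\sN(r)+\sD(R)+\cE\log\frac{eR}r\Big).
\]
\end{theorem}

\begin{proof}
Assume that $R=1$, and put
\[
t_0=\log r,\qquad \sA=\sup_{[r,1]}\sa,\qquad \sB=\sN(r)+\sD(1)+\cE\log(e/r).
\]
Let $T\ge4$ be a large number, and take $\delta_d=1/T$. Constants $C_T$ may depend on $T$, while constants $C$ do not. Let $p$ and $q$ be the minimizers in $\sN(r)$ and $\sD(1)$. Then $\|p\|_1+\|q\|_1\le C\sA$, and
\begin{equation}\label{ends}
\begin{aligned}
s^{-d}\|w-p\|_s&\le C_T\sB&&\text{for }re^{-T-2}\le s\le r,\\
s^{-d}\|w-q\|_s&\le C_T\sB&&\text{for }e^{-T-2}\le s\le1 .
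\end{aligned}
\end{equation}
If $r\ge e^{-T-2}$, then $\|p-q\|_1\le C_T\sB$, and the theorem follows from the orthogonality of $p$ and $q$. So let $r<e^{-T-2}$.

\emph{Step 1.} By \eqref{ends} and \eqref{cacc}, the $H^1$ norm of $\tilde w$ over any unit interval in $[t_0-T-1,-1]$ is at most $\sA'=C\sA+C_T\sB$.

Fix a unit interval $I\subset[t_0-1,-T-1]$. Let $\eta$ rise linearly from $0$ to $1$ on $[t_0-T-1,t_0-1]$. On $[t_0-1,-T-1]$ let $\eta'=T^{-1/2}\operatorname{sign}Q$ in $I$, and $\eta'=0$ outside $I$. Finally, let $\eta$ fall linearly to $0$ on $[-T-1,-1]$. Then $\frac12\le\eta\le\frac32$ on the middle interval, and
\[
\|\ell_0\|^2+\int(\eta')^2\|\tilde w\|_{L^2(\Sp)}^2\le C{\sA'}^2/T .
\]
On functions supported within bounded distance of $t$, the norm of $\ell_1$ is at most $\epsilon_t=C_T\cE+Ce^t\sA'/T$. The sum of $\epsilon_t$ over unit steps in the support of $\eta$ is at most $C_T\sB+C\sA/T$. Hence Proposition \ref{prop:weighted} and \eqref{Q} yield
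\[
\frac12\int\eta^2e_{\tilde w}+K_d(2d+n-2)\int\eta\eta'Q\le\frac{C\sA^2}T+C_T\sB^2 .
\]
On the first ramp we have $\eta\eta'\ge0$ and $Q\ge-\|\tilde w-p\|^2_{L^2(\Sp)}$. On the last one we have $\eta\eta'\le0$ and $Q\le\|\tilde w-q\|^2_{L^2(\Sp)}$. By \eqref{ends}, the ramps contribute at least $-C_T\sB^2$ to the second integral. We conclude that
\begin{equation}\label{step1}
\int_{t_0-1}^{-T-1}e_{\tilde w}+\int_I|Q|\le\mathsf E^2,\qquad\text{where }\mathsf E=CT^{-1/4}\sA+C_T\sB .
\end{equation}

\emph{Step 2.} Let $I=[t-1,t]$ with $t_0\le t\le-T-1$. Let $p_t$ and $q_t$ be the averages over $I$ of $\Pi_N\tilde w$ and $\Pi_D\tilde w$, and let $e_t^2=\int_Ie_{\tilde w}$. Norms of $p_t$ and $q_t$ are taken in $L^2(\Sp)$. Then
\begin{equation}\label{close}
\|\tilde w-p_t-q_t\|_{H^1(I\times\Sp)}\le Ce_t .
\end{equation}
We claim that
\begin{equation}\label{product}
\min\{\|p_t\|,\|q_t\|\}\le C(e_t+\epsilon_t).
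\end{equation}
We may assume that $p_t,q_t\neq0$, and dilate so that $t=0$. The restriction $f$ of $p_t\,\partial_nq_t$ to $\R^{n-1}$ is a nonzero \emph{odd} polynomial. Let $\psi(x)=\chi(|x|)f^-(x')/(\|p_t\|\|q_t\|)$, where $\chi\ge0$ is a fixed bump function supported in $(e^{-1},1)$. The Lipschitz norm of $\psi$ is at most $C$. As $\cN_d$ and $\cD_d$ have finite dimension,
\[
\int\nabla(p_t+q_t)\cdot\nabla\big(\psi(p_t+q_t)\big)=-\int_{\R^{n-1}}\psi f\ge c\|p_t\|\|q_t\| .
\]
We compare this with (b), tested with $\psi$, and use \eqref{close}. This gives $\|p_t\|\|q_t\|\le C(e_t+\epsilon_t)(\|p_t\|+\|q_t\|+e_t)$, and \eqref{product} follows.

\emph{Step 3.} The integral $\int_IQ$ differs from $\|p_t\|^2-\|q_t\|^2$ by at most $Ce_t^2$. So \eqref{step1}--\eqref{product} show that $\|\tilde w\|_{L^2(I\times\Sp)}\le C\mathsf E$ for every $I$ as in Step 2.

Taking $t=t_0$ and using \eqref{ends}, we get $\|p\|_1\le C\mathsf E$, and so $\sa(r)\le C\mathsf E$. Summing over annuli gives $\sa(s)\le C\mathsf E$ for $r\le s\le e^{-T-1}$. By \eqref{ends} again, $\|q\|_1\le C\mathsf E$, and the same bound for $\sa$ holds up to $s=1$. Hence $\sA\le CT^{-1/4}\sA+C_T\sB$. We now fix $T$ large and obtain $\sA\le C\sB$.

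Finally, $\|p_t-p_{t-1}\|+\|q_t-q_{t-1}\|\le C(e_t+e_{t-1})$. Summing \eqref{close} over annuli and using \eqref{product}, we find for $t=t_0+j\le-T-1$, $j=0,1,\dots$, that
\[
\min\{\sN,\sD\}(e^t)\le C\Big(\epsilon_t+\sum_{i=0}^je^{-i/2}e_{t-i}+e^{-j/2}\sA\Big).
\]
By \eqref{step1}, the squares of these quantities have sum at most $C\sB^2$. This bounds the integral in the theorem, since the remaining radii contribute at most $C\sA^2$.
\end{proof}

\section{Growth rates at boundary points}

In this section $w$ is dissipative with error zero, and its matrix satisfies the assumption of Theorem \ref{thm:three}. This is the case for $w\in\cS$, and for $w=u_x$ under Hypothesis \ref{hyp}.

\begin{definition}
We say that $w$ is \emph{$d$-low} on an interval of radii if $\sa_d(s)\le2C_d\,\sN_d(s')$ for all $s'\le s$ in that interval. We say that $w$ is \emph{$d$-high} on the interval if $\sa_d(s')\le2C_d\,\sD_d(s)$ for all such $s'\le s$.
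\end{definition}

Both conditions pass to $L^2$ limits. Roughly speaking, a $d$-low function vanishes to order less than $d$, or behaves like an element of $\cD_d$. A $d$-high function vanishes to order greater than $d$, or behaves like an element of $\cN_d$. Theorem \ref{thm:three} gives, for $s'\le s$ in the interval,
\begin{align}
\sa(s)\le C\sa(s'),\qquad\int_{s'}^s\sD^2\,\frac{d\rho}\rho&\le C\sa(s')^2\qquad\text{if $w$ is $d$-low},\label{low}\\
\sa(s')\le C\sa(s),\qquad\int_{s'}^s\sN^2\,\frac{d\rho}\rho&\le C\sa(s)^2\qquad\text{if $w$ is $d$-high}.\label{high}
\end{align}
In particular, a $d$-low function satisfies a doubling inequality. A function with $\|w\|_r>0$ cannot be both $d$-low and $d$-high on $(0,r]$. Indeed, $\sN$ would then be bounded below, contrary to \eqref{high}.

\begin{lemma}\label{lem:turn}
Let $w$ be defined in $B_R^+$. If $s'\le s\le R$ and
\begin{equation}\label{witness}
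\sa_d(s')>2C_d\,\sD_d(s),
\end{equation}
then $w$ is $d$-low on $(0,s']$. Consequently there is a \emph{turning radius} $t\in[0,R]$ such that $w$ is $d$-low on $(0,t]$ and, if $t<R$, $d$-high on $[t,R]\cap(0,R]$.
\end{lemma}

\begin{proof}
For $r\le s'$, Theorem \ref{thm:three} gives $\sup_{[r,s]}\sa\le C_d\sN(r)+\frac12\sa(s')$, and the last term can be absorbed. Let $t$ be the supremum of the radii $s'$ for which \eqref{witness} holds with some $s$, or $t=0$ if there are none. The second claim follows by continuity.
\end{proof}

\begin{lemma}\label{lem:start}
There are $d_0$, $r_0>0$ and $L_0>0$, depending only on $n,\lambda,M$, with the following property. Let $u$ be an element of $\cS$, or a monotone solution with $L\le L_0$, and let $0<\|u\|_1\le M\|u\|_{1/2}$. Then for each $x\in\overline{B'_{1/2}}$ there is $d\le d_0$ such that $u_x$ is $d$-low on $(0,r_0]$.
\end{lemma}

\begin{proof}
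Otherwise there are counterexamples $u_j,x_j$ for $d_0=j$ and $r_0=L_0=1/j$, with $\|u_j\|_1=1$. A subsequence converges in $L^2_{\rm loc}$ to a solution of an equation with constant coefficients, which is nonzero because $\|u_j\|_{1/2}\ge1/M$. So a subsequence of $(u_j)_{x_j}$ converges near the origin to a nonzero $w\in\cS$. By Corollary \ref{cor:sucp}, $\sa_d(w,r)\to\infty$ as $r\to0$ for some $d$. Hence $w$ satisfies \eqref{witness} for some $s'\le s$, and so does $(u_j)_{x_j}$ for large $j$. Lemma \ref{lem:turn} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uc}]
For $r\le r_0/2$, the doubling inequality follows from Lemma \ref{lem:start} and \eqref{low}. By compactness and the analyticity of harmonic functions, $\|w\|_{x,r_0/2}\ge c(n,M)\|w\|_1$. These two facts imply both assertions.
\end{proof}

\begin{lemma}\label{lem:open}
Assume Hypothesis \ref{hyp}. There is $c_d\in(0,\frac12)$ with the following property. If $u_x$ is $d$-low on $(0,r]$, with $r\le1$ and $\|u_x\|_r>0$, and if $|y-x|\le c_dr$, then $u_y$ is $d$-low on $(0,c_dr]$.
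\end{lemma}

\begin{proof}
Let $s'=e^{-T}r$ with $T$ large. By \eqref{low} there is $s\in[4s',r]$ such that $\sD(u_x,s)\le CT^{-1/2}\sa(u_x,s')$, and the corresponding minimizer $q$ satisfies $\|q\|_1\le C\sa(u_x,s')$. If $c_de^T$ is small, then \eqref{change} gives
\[
\sD(u_y,s/2)\le C\big(T^{-1/2}+c_de^T\big)\sa(u_x,s'),\qquad \sa(u_x,s')\le C\sa(u_y,2s').
\]
Choose $T$ large and then $c_d$ small. Then $u_y$ satisfies \eqref{witness} with the radii $2s'$ and $s/2$.
\end{proof}

\begin{lemma}\label{lem:acf}
Let $w\in\cS$ in $\R^n_+$. Suppose that $R_j^{-1}w(R_j\cdot)\to bx_n$ in $L^2(B_1^+)$, for some $b\in\R$ and some $R_j\to\infty$. Then $w$ does not change sign.
\end{lemma}

\begin{proof}
The even extensions of $w^\pm$ are subharmonic and have product zero. By the theorem of Alt, Caffarelli and Friedman \cite{ACF},
\[
\Phi(R)=R^{-4}\int_{B_R}\frac{|\nabla w^+|^2}{|x|^{n-2}}\int_{B_R}\frac{|\nabla w^-|^2}{|x|^{n-2}}
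\]
is nondecreasing, and $\Phi(R)\le CR^{-4}\|w^+\|_{2R}^2\|w^-\|_{2R}^2$. (The proof uses only the $H^1$ traces on almost every sphere, so continuity across $\R^{n-1}$ is not needed.) Thus $\Phi(R_j/2)\to0$, whence $\Phi\equiv0$ and one of $w^\pm$ is constant.
\end{proof}

\begin{lemma}\label{lem:Z}
Let $u$ satisfy Hypothesis \ref{hyp}, or let $u\in\cS$. If $x\in Z(u)$, then $u_x$ is $1$-high on every interval $(0,R]$, $R\le1$, for which it is defined in $B_R^+$.
\end{lemma}

\begin{proof}
Otherwise $u_x$ is $1$-low near $0$. By \eqref{low}, along some sequence $r\to0$ the functions $u_x(r\cdot)/\|u_x\|_r$ converge to a nonzero $w\in\cS$ which is $1$-low on $(0,\infty)$. By \eqref{low} again, $\sa_1(w,R)$ is bounded for $R\ge1$, and $\sD_1(w,R_j)\to0$ for some $R_j\to\infty$. Lemma \ref{lem:acf} and the strong maximum principle show that $w$ has a strict sign. By Lemma \ref{lem:pos}, so does $u$ near $x$, a contradiction.
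\end{proof}

\section{Differences of solutions}

We first show that a solution and one of its differences cannot follow opposite boundary conditions.

\begin{lemma}\label{lem:couple}
For each $d\ge1$ and $M\ge1$ there is $\eps>0$ with the following property. Assume Hypothesis \ref{hyp}, and let $v=u_y-u_x$ and $s\le1$. Suppose that
\[
\|u_y\|_s\le M\|u_x\|_s,\qquad \delta s\le\eps,\qquad \delta|x-y|\,\|u_x\|_s<\eps\|v\|_s .
\]
Then neither of the following can hold:
\begin{enumerate}
\item[(i)] $\sN_d(u_x,s)\le\eps\,\sa_d(u_x,s)$ and $\sD_d(v,s)\le\eps\,\sa_d(v,s)$;
\item[(ii)] $\sD_{d+1}(u_x,s)\le\eps\,\sa_{d+1}(u_x,s)$ and $\sN_d(v,s)\le\eps\,\sa_d(v,s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\eps\to0$, and let $t=\|v\|_s/\|u_x\|_s\le M+1$. Along a subsequence, $t\to t_*$, and
\[
\frac{u_x(s\,\cdot)}{\|u_x\|_s}\to p,\qquad\frac{v(s\,\cdot)}{\|v\|_s}\to q\qquad\text{in }L^2(B_1^+).
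\]
The limits are nonzero. We have $(p,q)\in\cN_d\times\cD_d$ in case (i), and $(p,q)\in\cD_{d+1}\times\cN_d$ in case (ii).

Let $h\in\R^{n-1}$ be small in terms of $M$. By Lemma \ref{lem:diff}, $u_y-u_x(\cdot+tsh)$ is dissipative in $B^+_{s/4}$, with error at most $C(M)\eps\|v\|_s$. After dilation and division by $\|v\|_s$, these functions are bounded in $L^2$, by \eqref{cacc}. They converge weakly to $q-p_h$, where
\[
p_h=\frac{p(\cdot+t_*h)-p}{t_*}\ \text{ if }t_*>0,\qquad p_h=h\cdot\nabla'p\ \text{ if }t_*=0 .
\]
Hence $q-p_h\in\cS$. On $B'_{1/4}$ this means that $p_h\,\partial_nq\le0$ in case (i), and $q\,\partial_np_h\le0$ in case (ii). Both expressions vanish at $h=0$. Differentiating there, we get $\partial_nq\,\nabla'p\equiv0$, respectively $q\,\nabla'\partial_np\equiv0$, on $\R^{n-1}$. This is impossible, because in each product both factors are nonzero polynomials.
\end{proof}

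\begin{proposition}\label{prop:two}
For each $d\ge1$ there is $\alpha\in(0,\frac12)$ with the following property. Assume Hypothesis \ref{hyp}, and let $0<\rho\le\theta\le1$ with $\delta\rho\le\theta^4$. Suppose that $u_x$ is $(d+1)$-low on $(0,\rho/\theta]$ and $d$-high on $[\theta\rho,\rho/\theta]$. Let $Y$ be the set of points $y$ such that $|y-x|\le\rho$ and $u_y$ is $d$-high on $[\theta\rho,\rho/\theta]$.
\begin{enumerate}
\item[(i)] If $\theta\le c$, then $\|u_y-u_x\|_R\le C\theta^{2\alpha}\|u_x\|_R$ for all $y\in Y$ and $\rho\le R\le\rho\,\theta^{-1/2}$.
\item[(ii)] If $x\in Z(u)$, there is a unit vector $\nu\in\R^{n-1}$ such that $|(y-x)\cdot\nu|\le C\theta^\alpha\rho$ for all $y\in Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\theta$ is small.

(i) Put $v=u_y-u_x$, $\mathsf m(s)=\sa_d(u_x,s)+\sa_d(u_y,s)$, and $\bar R=\rho/(8\theta)$. By \eqref{change}, \eqref{cacc} and the doubling inequality for $u_x$,
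\begin{equation}\label{apriori}
\|u_y\|_{2s}\le C\|u_x\|_s,\qquad\|v\|_s\le C\frac\rho s\|u_x\|_s\qquad\text{for }\rho\le s\le\bar R .
\end{equation}
We may assume that $\|v\|_R>\theta\|u_x\|_R$. For $\theta\rho\le s\le\bar R$ we have $\mathsf m(2s)\le C\theta^{-1}\sa_d(u_x,R)$. This follows from \eqref{high} if $2s\le R$, and from \eqref{apriori} and \eqref{low}, at level $d+1$, if $2s>R$. Hence
\begin{equation}\label{small}
\delta\rho\,\mathsf m(2s)\le C\theta^2\sa_d(v,R)\qquad\text{for }\theta\rho\le s\le\bar R .
\end{equation}
By Lemma \ref{lem:diff}, Theorem \ref{thm:three} applies to $v$ on every subinterval of $[\theta\rho,\bar R]$, and the term containing $\cE$ is at most $\theta\,\sa_d(v,R)$. We distinguish two cases.

\emph{Case 1: $\sa_d(v,R)>4C_d\sD_d(v,s)$ for some $s\in[R,\bar R]$.} As in Lemma \ref{lem:turn}, we find that $\sup_{[s',R]}\sa_d(v)\le2C_d\sN_d(v,s')$ for $\theta\rho\le s'\le R$. In particular $\sa_d(v,R)\le C\sa_d(v,s')$. So the error term is harmless, and $v$ satisfies \eqref{low} on $[\theta\rho,R]$.

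Let $\mathsf P=\sa_d(v)/\mathsf m$, so that $\mathsf P\le1$. We claim that, if $T=T(n,d)$ is large, then
\[
\mathsf P(e^Ts)\le\tfrac12\mathsf P(s)\qquad\text{whenever }[s,e^Ts]\subset[\theta\rho,R].
\]
Suppose not. Up to constants, $\sa_d(v)$ is decreasing and $\mathsf m$ is increasing. So each of them is comparable to a constant on $[s,e^Ts]$, with ratio independent of $T$. By the integral bounds in \eqref{low} and \eqref{high}, there is a radius in this interval at which
\[
\sN_d(u_x)+\sN_d(u_y)\le CT^{-1/2}\mathsf m,\qquad\sD_d(v)\le CT^{-1/2}\sa_d(v).
\]
After exchanging $x$ and $y$ if necessary, this contradicts Lemma \ref{lem:couple}(i) with $M=1$. The hypotheses of that lemma hold by \eqref{small} and because $\delta\bar R\le\theta^3$.

Iterating the claim, we obtain $\mathsf P(R)\le C(\theta\rho/R)^\gamma\le C\theta^\gamma$, where $\gamma=(\log2)/T$. In view of \eqref{apriori}, $\|v\|_R\le C\theta^\gamma\|u_x\|_R$.

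\emph{Case 2: $\sa_d(v,R)\le4C_d\sD_d(v,s)$ for all $s\in[R,\bar R]$.} Theorem \ref{thm:three} on $[R,s]$ gives $\sup_{[R,s]}\sa_d(v)\le C\sD_d(v,s)$. So $v$ satisfies \eqref{high} on $[R,\bar R]$. Now let
\[
\mathsf P(s)=\frac{\sa_d(v,s)}{\sa_{d+1}(u_x,s)}=\frac{s\|v\|_s}{\|u_x\|_s},
\]
which is at most $C\rho$ by \eqref{apriori}. Up to constants, the numerator is increasing and the denominator is decreasing. The argument of Case 1, with Lemma \ref{lem:couple}(ii) in place of (i), gives $\mathsf P(s)\le\frac12\mathsf P(e^Ts)$ whenever $[s,e^Ts]\subset[R,\bar R]$. Hence $\mathsf P(R)\le C\rho(\theta R/\rho)^\gamma$, and so $\|v\|_R\le C\theta^{\gamma/2}\|u_x\|_R$.

This proves (i) with $\alpha=\gamma/4$.

(ii) Let $R=\rho\,\theta^{-\alpha}$. We claim that there is $\varphi\in C_c^\infty(B_1^+)$ with $\|\varphi\|_{C^2}\le1$ such that the vector
\[
\xi=\int u_x(Rz)\nabla'\varphi(z)\,dz
\]
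satisfies $|\xi|\ge c\|u_x\|_R$. Suppose this fails along a sequence with $\theta\to0$ and $c\to0$. By the doubling inequality, the functions $u_x(R\,\cdot)/\|u_x\|_R$ then converge in $L^2(B_1^+)$, along a subsequence, to a nonzero harmonic function of $x_n$ alone. By Lemma \ref{lem:Z} the limit is $1$-high on $(0,1]$. But no nonzero function $a+bx_n$ is $1$-high on $(0,1]$, and the claim follows.

For $y\in Y$, we use \eqref{change}, change variables, and expand $\varphi$ to second order. This gives
\[
\Big|\int v(Rz)\varphi(z)\,dz+\frac{h\cdot\xi}R\Big|\le C\Big(\frac{\rho^2}{R^2}+\delta\rho\Big)\|u_x\|_R\le C\theta^{2\alpha}\|u_x\|_R .
\]
By (i), $|h\cdot\xi|\le CR\theta^{2\alpha}|\xi|=C\rho\,\theta^\alpha|\xi|$. Since $h=T_x^{-1}(y-x)$ and $\xi$ does not depend on $y$, this proves (ii).
\end{proof}

\section{Blow-ups}

\begin{lemma}\label{lem:planar}
Let $w\not\equiv0$ be an exact solution in $\R^n_+$ which depends only on $(x_1,x_n)$. Suppose that $w$ is $d$-high and $(d+1)$-low on $(0,\infty)$. Then $Z(w)\subset\{x_1=0\}$.
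\end{lemma}

\begin{proof}
Write $w=U(x,y)$ and $z=x+iy$. The function $F=U_x-iU_y$ is holomorphic for $y>0$, and it belongs to $H^1$ locally up to the real axis. Let $j$ be as in Lemma \ref{lem:limit}. By the chain rule for convex functions \cite[Lemme 3.3]{B2}, the function $G(x)=j(U(x,0))\ge0$ is locally absolutely continuous, and $G'=U_xU_y$. Thus
\[
\Im F^2=-2G'\qquad\text{on the real axis}.
\]
Suppose that some $b\ne0$ belongs to $Z(w)$. By reflection we may assume that $b>0$. By \eqref{high} and Lemma \ref{lem:Z}, $U$ vanishes at $0$ and at $b$, and hence so does $G$.

\emph{Step 1: choice of a third point.} Since $j$ is convex and has its minimum at $0$, there is $a\in(0,b)$ which is both an extremum point of $U(\cdot,0)$ and a maximum point of $G$ on $[0,b]$. If $U(\cdot,0)$ is constant on a one-sided neighborhood of $a$, we move $a$ into its interior. Then $U_x$ vanishes on the axis near $a$, and $\|U_x\|_{a,r}=O(r)$ by reflection. Otherwise $U(\cdot,0)$ is not monotone near $a$. Then $a\in Z(\partial_1w)$, and the same bound follows from Lemma \ref{lem:Z} and \eqref{high}. In either case \eqref{cacc} gives $\|\nabla F\|_{a,r}=O(1)$. Therefore $F(a+\eps z)$ tends in $H^1_{\rm loc}$ to a purely imaginary constant $ic_a$ as $\eps\to0$.

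By \eqref{high} and \eqref{low}, we may choose sequences $\eps\to0$, one for the point $0$ and one for $b$, and a sequence $R\to\infty$, along which $\sN_d(w,4\eps)$, $\sN_1(w_b,4\eps)$ and $\sD_{d+1}(w,4R)$ tend to zero. Applying \eqref{cacc} to $w$ and to $\partial_1w$, we obtain along subsequences
\[
\eps^{1-d}F(\eps z)\to c_0z^{d-1},\qquad F(b+\eps z)\to c_b,\qquad R^{-d}F(Rz)\to ic_\infty z^d,
\]
with $c_0,c_b,c_\infty$ real. The convergence is weak in $H^1$, and hence strong in $L^2$ on the boundary of the unit half-disc.

\emph{Step 2: a contour integral.} Let $H(z)=z^{1-2d}(z-a)^{-1}(z-b)^{-1}$. We integrate $F^2H$ over the boundary of the half-disc of radius $R$, with small half-discs around $0$, $a$ and $b$ removed. Let $\mathcal I$ be the real part of the contour. Taking imaginary parts in Cauchy's theorem, we get
\begin{equation}\label{contour}
\frac2\pi\int_{\mathcal I}HG'\,dx+\frac{c_0^2}{ab}+\frac{c_a^2}{a^{2d-1}(b-a)}+\frac{c_b^2}{b^{2d-1}(b-a)}+c_\infty^2=o(1).
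\end{equation}
The poles of $H$ are real and $H$ has no zeros. So $H'$ has exactly two real zeros, $x_-\in(0,a)$ and $x_+\in(a,b)$. We have $H'>0$ on $(x_-,a)\cup(a,x_+)$, and $H'\le0$ elsewhere. Moreover $H(x_-)>0>H(x_+)$.

We integrate by parts, using the primitive $G-G(a)\le0$ on $(x_-,x_+)$ and the primitive $G\ge0$ elsewhere. The boundary terms at $\pm R$ are nonnegative. Those at the small half-discs tend to zero, because $U_xU_y$ vanishes on the axis for each of the limits in Step 1. Hence
\[
\liminf\int_{\mathcal I}HG'\,dx\ge\big(H(x_-)-H(x_+)\big)G(a)+\int_{\R\setminus[0,b]}|H'|\,G\,dx .
\]
Together with \eqref{contour}, this forces $G\equiv0$ and $c_0=c_b=c_\infty=0$.

Thus $F^2$ is real on the axis and extends to an entire function. Since $c_\infty=0$, it is a polynomial of degree at most $2d-1$. Since $c_0=c_b=0$, it vanishes at $b$, and to order at least $2d-1$ at $0$. So $F\equiv0$ and $w\equiv0$, a contradiction.
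\end{proof}

The next result says that, near a point whose order has dropped, the points which keep their order down to much smaller scales lie close to a plane of codimension two in $\R^{n-1}$. A plane of dimension $-1$ is understood to be empty.

\begin{proposition}\label{prop:rigid}
For all $d\ge1$, $K\ge1$ and $\eta>0$ there is $\theta\in(0,\eta)$ with the following property. Assume Hypothesis \ref{hyp}. Let $x\in Z(u)$ and $0<r\le\theta$, and suppose that $u_x$ is $d$-low on $(0,r]$ and $(d+1)$-low on $(0,r/\theta]$. Let $Y$ be the set of points $y\in B'_{Kr}(x)$ such that $u_y$ is $d$-high on $[\theta r,r/\theta]$ and $(d+1)$-low on $(0,r/\theta]$. Then $Y$ lies within distance $\eta r$ of an affine plane of dimension $n-3$.
\end{proposition}

\begin{proof}
Take a sequence of counterexamples with $\theta\to0$. In each of them we can pick $n-1$ points of $Y$, each at distance at least $\eta r$ from the affine span of the preceding ones. Along a subsequence, $u_x(r\cdot)/\|u_x\|_r$ converges to a nonzero exact solution $w$ in $\R^n_+$ which is $d$-low on $(0,1]$. By Lemma \ref{lem:pos}, $0\in Z(w)$. The rescaled points converge to affinely independent points $y_0,\dots,y_{n-2}$, and each $w_{y_i}$ is $d$-high and $(d+1)$-low on $(0,\infty)$.

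Let $h=y_i-y_0$. We apply Proposition \ref{prop:two}(i) to dilations of $w$, with $\delta=0$, and let the parameter $\theta$ of that proposition tend to zero. This gives $w(\cdot+h)=w$. For $t\in\R$, the function $v=w(\cdot+th)-w\in\cS$ is then $h$-periodic, with mean zero over each period. By Poincar\'e's inequality and \eqref{cacc},
\[
\|v\|_R\le C\frac{|h|}R\|v\|_{4R}\qquad\text{for }R\ge|h|.
\]
Since $v$ grows at most polynomially, iteration gives $v\equiv0$.

Thus $w$ is invariant along the $(n-2)$-plane through $y_0,\dots,y_{n-2}$. By Lemma \ref{lem:planar}, this plane contains the origin. But then $w$ is both $d$-high and $d$-low on $(0,1]$, which is impossible.
\end{proof}

\section{Measure and rectifiability of the free boundary}

Let $\mathfrak m$ be the measure on the set of lines in $\R^{n-1}$ obtained by choosing a direction $e$ uniformly, and then a point of $e^\perp$ according to $\mathcal H^{n-2}$. The lines meeting a ball of radius $r$ have measure $c(n)r^{n-2}$, and their directions are uniformly distributed. If $n=2$ there is a single line, and the proof below remains valid, since the families of lines which it discards are then empty.

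\begin{proposition}\label{prop:cover}
Let $d\ge0$ and assume Hypothesis \ref{hyp}. Let $E\subset Z(u)\cap B_1'$, and suppose that $u_x$ is $(d+1)$-low on $(0,1]$ for every $x\in E$.
\begin{enumerate}
\item[(i)] For each $\epsilon\in(0,1]$, the set $E$ can be covered by $C\epsilon^{2-n}$ balls of radius $\epsilon$.
\item[(ii)] Suppose in addition that $d\ge1$, that $E$ is compact, and that $u_x$ is $d$-high on $(0,1]$ for every $x\in E$. Then $\mathcal H^{n-2}(E)\le C\,\mathfrak m\{l:l\cap E\ne\emptyset\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $d$. If $d=0$, then $E$ is empty by Lemma \ref{lem:Z}. Let $d\ge1$. After splitting $E$ into boundedly many pieces, we may assume that its diameter is at most a small constant $r_1$. We will choose $K$ and $r_1$ first, then $\eta$, and then $\theta_0=\theta(d,K,\eta)$ from Proposition \ref{prop:rigid}.

For $x\in E$ let $t_x\in[0,1]$ be the turning radius of $u_x$ at level $d$, and put $r_x=\max\{t_x,\epsilon\}$. By Vitali's lemma there are points $x_i\in E$, with $r_i=r_{x_i}$, such that the balls $B_i=B'_{c_dr_i/5}(x_i)$ are disjoint and the balls $B'_{c_dr_i}(x_i)$ cover $E$. The number of indices with $r_i\ge\theta_0$ is bounded. For the others, we will prove that
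\begin{equation}\label{pack}
\sum_{r_i<\theta_0}r_i^{n-2}\le C\,\mathfrak m\Big\{l:l\cap\bigcup_iB_i\ne\emptyset\Big\}.
\end{equation}

Let $r_i<\theta_0$. We say that a line \emph{selects} $i$ if it meets $B_i$, and meets no ball $B_j$ of either of the following types:
\begin{enumerate}
\item[(A)] $r_j\le r_i$ and $|x_j-x_i|\ge Kr_i$;
\item[(B)] $r_j\le\theta_0r_i$ and $|x_j-x_i|<Kr_i$.
\end{enumerate}
We claim that at least half of the lines which meet $B_i$ select $i$.

Consider the balls of type (A) with $\rho/2<|x_j-x_i|\le\rho$, where $\rho$ is dyadic and $Kr_i\le\rho\le2r_1$. Proposition \ref{prop:two}(ii) applies at $x_i$ with $\theta=\max\{r_i/\rho,\rho^{1/4}\}$. It gives a single unit vector $\nu$ such that $|(x_j-x_i)\cdot\nu|\le C\theta^\alpha\rho$ for all these $j$. The direction $e$ of a line which meets $B_i$ and one of these balls satisfies $|e\cdot\nu|\le C\theta^\alpha$. Summing over $\rho$, we see that, among the lines which meet $B_i$, the proportion meeting a ball of type (A) is at most $C(K^{-\alpha}+r_1^{\alpha/4})$. We fix $K$ and $r_1$ so that this is less than $1/4$.

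If there is a ball of type (B), then $r_i>\epsilon$, and so $u_{x_i}$ is $d$-low on $(0,r_i]$. By Proposition \ref{prop:rigid}, all balls of type (B) lie within $2\eta r_i$ of an $(n-3)$-dimensional disc of radius $Kr_i$. The lines which meet them have measure at most $CK^{n-3}\eta\,r_i^{n-2}$. We fix $\eta$ so that this is less than a quarter of the measure of the lines which meet $B_i$. The claim follows.

Suppose that a line selects both $i$ and $j$, with $r_j\le r_i$. Then $|x_j-x_i|<Kr_i$ and $r_j>\theta_0r_i$. Since the balls are disjoint, a line selects at most $C(K/\theta_0)^{n-1}$ indices. Integrating over all lines, we obtain \eqref{pack}.

In particular, $\sum_ir_i^{n-2}\le C$. If $c_dr_i\le\epsilon$, then $B'_{c_dr_i}(x_i)$ is contained in one ball of radius $\epsilon$. Otherwise $r_i=t_{x_i}$. By Lemma \ref{lem:open}, $u_y$ is then $d$-low on $(0,c_dr_i]$ for all $y\in B'_{c_dr_i}(x_i)$. The inductive hypothesis, after a translation and a dilation, covers $E\cap B'_{c_dr_i}(x_i)$ by $C(r_i/\epsilon)^{n-2}$ balls of radius $\epsilon$. Summing over $i$ proves (i).

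In case (ii) we have $r_i=\epsilon$ for all $i$. As $\epsilon\to0$, the set of lines which meet the closed $\epsilon$-neighborhood of $E$ decreases to the set of lines which meet $E$. So (ii) follows from \eqref{pack}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
Let $x\in Z(u)\cap\overline{B'_{1/2}}$. By Lemma \ref{lem:start}, $u_x$ is $d$-low on $(0,r_0]$ for some $d\le d_0$. If $L_0$ is small, a fixed dilation of $u_x$ satisfies Hypothesis \ref{hyp} for all levels up to $d_0$. Lemma \ref{lem:open} and Proposition \ref{prop:cover}(i) give the covering estimate in a neighborhood of $x$ of size $c(n,\lambda,M)$. A bounded number of these neighborhoods cover $Z(u)\cap B'_{1/2}$.

To prove rectifiability, we may assume $n\ge3$ and work in one of these neighborhoods. For $y\in Z(u)$ let $d$ be the least integer such that $u_y$ is $(d+1)$-low on some interval $(0,r]$. Then $d\ge1$ by Lemma \ref{lem:Z}, and $u_y$ is $d$-high on $(0,r]$ by Lemma \ref{lem:turn}. Both conditions are closed. So $Z(u)$ is a countable union of compact sets to which, after a dilation, Proposition \ref{prop:cover}(ii) applies.

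The Besicovitch--Federer theorem \cite[Theorem 18.1]{M} states that a purely $(n-2)$-unrectifiable set of finite $\mathcal H^{n-2}$ measure in $\R^{n-1}$ has null projection onto almost every hyperplane. By Proposition \ref{prop:cover}(ii), every purely unrectifiable compact subset of one of our sets is therefore $\mathcal H^{n-2}$-null. Hence $Z(u)\cap B'_{1/2}$ is rectifiable.

Finally, let $L$ be arbitrary, and suppose that $u$ does not vanish to infinite order at $x_0$. Then there are $M$ and arbitrarily small radii $r$ such that $0<\|u\|_{x_0,r}\le M\|u\|_{x_0,r/2}$. When $rL\le L_0$, the first part applies to $u(x_0+r\cdot)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:laws}]
By symmetry it suffices to treat $\partial\{u>t\}\cap B'_{1/2}$, which we may assume to be nonempty. As in Lemma \ref{lem:limit}, the tangential derivatives of $u$ belong to $\cS$, and $u$ is continuous up to $B_1'$. Let
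\[
s=\inf\{b:b\in\beta(z),\ z>t\}<\infty .
\]
Let $x\in\partial\{u>t\}$, so that $u(x)=t$. We claim that there is no $s'>s$ such that $u-t\ge s'x_n$ near $x$. Indeed, by monotonicity and continuity, $\partial_nu\le s'$ on $B_1'$ near $x$. So the even extension of $u-t-s'x_n$ would be nonnegative, superharmonic, and zero at $x$. It would then vanish near $x$, which is impossible.

If $s=-\infty$, then $u\ge t$ on $B_1'$, and a barrier gives $u-t\ge-Cx_n$ near $x$, contrary to the claim. So $s$ is finite, and $s\in\beta(t)$ by maximality. Hence $\tilde u=u-t-sx_n$ is an exact solution. We cannot have $\tilde u\le0$ near $x$. Nor can we have $\tilde u\ge0$ near $x$, since Hopf's lemma would give $\tilde u\ge cx_n$, again contrary to the claim. Therefore $\partial\{u>t\}\subset Z(\tilde u)$.

It remains to bound the doubling ratio of $\tilde u$ at a point $x\in Z(\tilde u)\cap B'_{1/2}$. Let $\varphi$ be a bump function of unit mass in $B'_{1/4}(x)$, and put $\bar u(x_n)=\int\tilde u\varphi\,dx'$. Then $\bar u''=\int\nabla'u\cdot\nabla'\varphi\,dx'$. By Poincar\'e's inequality, there are $a,b\in\R$ such that
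\[
\|\tilde u-a-bx_n\|_{x,1/4}\le C\|\nabla'u\|_1 .
\]
By Lemma \ref{lem:Z}, $\tilde u_x$ is $1$-high on $(0,1/4]$. This condition is closed, and no nonzero function $a+bx_n$ satisfies it. So compactness gives $|a|+|b|\le C\|\nabla'u\|_1$, and $\|\tilde u\|_{x,1/4}\le C\|\nabla'u\|_1$.

On the other hand, we use \eqref{cacc}, and apply Theorem \ref{thm:uc} to the derivative $\partial_iu$, $i<n$, for which $\|\partial_iu\|_{1/2}$ is largest. This gives
\[
\|\tilde u\|_{x,1/8}\ge c\|\nabla'u\|_{x,1/16}\ge c(n,M)\|\nabla'u\|_1 .
\]
Thus Theorem \ref{thm:var} applies to $\tilde u$ in $B^+_{1/4}(x)$, with constants depending only on $n$ and $M$. A bounded number of the balls $B'_{1/8}(x)$ cover $Z(\tilde u)\cap B'_{1/2}$.
\end{proof}

\section{The regular set}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
After an affine change of variables, we may assume that $x_0=0$, that $A(0)=I$, and that Hypothesis \ref{hyp} holds. As $\sa_2(u,r)$ is unbounded, $u$ satisfies \eqref{witness} with $d=2$, and this strict inequality is stable. Hence there is $r_0>0$ such that $w_x$ is nonzero and $2$-low on $(0,r_0]$, whenever $x\in B'_{2r_0}$ and $w$ is either $u$ or $u_k$ with $k$ large. Near each point of $B'_{2r_0}\setminus Z(w)$ the function $w$ has a strict sign in the upper half-space, and this sign is locally constant.

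We claim that for every $\eps>0$ the following holds, for all $r\le r_1(\eps)$, all such $w$, and all $x\in Z(w)\cap B'_{r_0}$. There is a unit vector $e\in\R^{n-1}$ such that $w$ is positive near the points $y\in B_r'(x)$ with $(y-x)\cdot e\ge\eps r$, and negative near those with $(y-x)\cdot e\le-\eps r$.

If not, we take a sequence of counterexamples with $r\to0$. Along a subsequence, $w_x(r\cdot)/\|w_x\|_r$ converges to a nonzero exact solution $W$ which is $2$-low on $(0,\infty)$. By Lemmas \ref{lem:pos} and \ref{lem:Z}, $0\in Z(W)$ and $W$ is $1$-high on $(0,\infty)$. By \eqref{low}, $R_j^{-2}W(R_j\cdot)$ converges to an element of $\cD_2$ for some $R_j\to\infty$. So Lemma \ref{lem:acf} shows that no tangential derivative $\partial_eW$ changes sign.

By the strong maximum principle, $\partial_eW\equiv0$ whenever $\partial_eW(e_n)=0$. Thus, after a rotation, $W$ depends only on $(x_1,x_n)$, and $\partial_1W\ge0$. Lemma \ref{lem:planar} gives $Z(W)=\{x_1=0\}$. Since $W$ is monotone in $x_1$ and changes sign at $0$, it is positive near the points of $\R^{n-1}$ with $x_1>0$, and negative near those with $x_1<0$. Lemma \ref{lem:pos} transfers these signs to the sequence, and the claim follows.

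Fix $\eps$ small. Every segment in $B_r'(x)$ which crosses the slab $\{|(y-x)\cdot e|\le\eps r\}$ meets $Z(w)$. In particular, $Z(w)\cap B_r'(x)$ contains $n-1$ points in general position, uniformly in $w$, $x$ and $r$. On the other hand, Proposition \ref{prop:two}(ii), with $d=1$ and $\theta=r^{1/4}$, shows that this set lies within $Cr^{1+\alpha/4}$ of a hyperplane $P_{x,r}$ through $x$. It follows that the angle between $P_{x,r}$ and $P_{y,r/2}$ is at most $Cr^{\alpha/4}$ for $y\in Z(w)\cap B'_{r/2}(x)$.

Summing over dyadic radii, we find that $P_{x,r}$ converges as $r\to0$ to a tangent plane, which is H\"older continuous in $x$ with exponent $\alpha/4$. Hence, in a ball of fixed size around $x$, the set $Z(w)$ is a $C^{1,\alpha/4}$ graph with bounds independent of $w$. The graph has no holes, by the crossing property above.

Finally, by Lemma \ref{lem:pos}, the signs of $u$ on the two sides of $Z(u)$ persist for $u_k$, outside any given neighborhood of $Z(u)$. Hence $Z(u_k)$ has points arbitrarily close to $0$ for large $k$, and the graphs $Z(u_k)$ converge uniformly to $Z(u)$ near $0$. The uniform $C^{1,\alpha/4}$ bound upgrades this to convergence in $C^1$.
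\end{proof}

\end{document}
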